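\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sX}{\mathsf X}
\newcommand{\e}{\mathrm e}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Genuine Many-Body Localization in\\ Translation-Invariant Bose-Hubbard Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study chains of Bose-Hubbard type, without disorder, at infinite temperature. Localization in such models is known to persist for very long times, and it is widely expected to fail eventually because resonant spots can move. We prove that it need not fail. For a class of very steep on-site interactions, and for almost every translation-invariant nearest-neighbour coupling, of any strength, the Hamiltonian is diagonalized by a quasi-local unitary. There is thus a complete set of local integrals of motion, and a many-body Nekhoroshev estimate holds for all times. Quasi-locality is meant in the Hilbert-Schmidt norm, with algebraic tails. For on-site interactions that grow only exponentially, we prove that the Green-Kubo conductivity vanishes at high density for every coupling, including the usual hopping. Polynomial interactions are not covered.
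\end{abstract}

\section{Introduction}

\subsection{Asymptotic and genuine localization}

A quantum chain is many-body localized (MBL) if its Hamiltonian is diagonalized by a unitary that maps local observables to quasi-local ones. It then has a complete set of local integrals of motion \cite{SPA,HNO,Imbrie,Huv}. The standard examples have quenched disorder. It has long been asked whether the randomness of a thermal configuration can do the same job in a translation-invariant system \cite{KM,Carleo,SM,GF}.

The rigorous results go part of the way. De Roeck and Huveneers \cite{DHasym}, for on-site interactions $N_x^q$ with $q>2$, and Bols and De Roeck \cite{BD}, for the Bose-Hubbard case $q=2$, proved \emph{asymptotic localization}: transport is negligible up to times that exceed any power of the temperature or of the density. These results say nothing about infinite times, and the authors of \cite{BD} expect localization in models of this type to break down there. The reason is the scenario of \cite{DHscen}. Without disorder, a resonant spot is not tied to one place, so a rare large spot should be able to travel and thermalize the sample. It is argued in \cite{DHscen} that this happens for all generic translation-invariant short-range Hamiltonians; see also \cite{Yao,HH}.

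We show that bosonic chains can escape this scenario.

\subsection{Steep interactions}

We consider Hamiltonians
\begin{equation}\label{eq:H}
H=\sum_x U(N_x)+\sum_x V_{x,x+1},
\end{equation}
where $V$ contains single-particle hopping and a density-density interaction, and is the same on every bond. As in \cite{BD}, the state is the infinite-temperature state $\e^{-\mu N}$. There are two kinds of results.

\paragraph{Localization.} If $U$ grows steeply enough, in a sense made precise in Section \ref{sec:results}, then $H$ is MBL for almost every $V$. No smallness of $V$ is needed. To our knowledge, this is the first proof of MBL for a generic family of translation-invariant local Hamiltonians.

\paragraph{Vanishing conductivity.} If $U(n)=\e^{\kappa n}$ and the density is high, then transport is subdiffusive at all times and the Green-Kubo conductivity is zero. This holds for every $V$, in particular for the plain hopping $g(a_x^*a_{x+1}+a_xa_{x+1}^*)$.

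\medskip
The mechanism is that the occupation numbers are unbounded. A resonant spot does move, but a typical configuration contains barriers of every height, and a given spot eventually meets one that it cannot cross.

The limits of these results should be stated at once. We do not decide the question for $U(n)=n^2$ or any other polynomial. For localization, $U$ has to grow about as fast as a triple exponential, with a lag between even and odd occupation numbers. In our state the particle density is finite, with exponential tails, but the mean energy per site is infinite, and we claim nothing at finite temperature. Hopping must be between nearest neighbours. Finally, the tails of our integrals of motion are bounded by a power of the distance, whereas the definitions in \cite{DHscen,Huv} ask for an exponential.

\subsection{Related work}

Translation-invariant models with localization have been built from static local charges, which act as disorder \cite{Smith}, and by simulating a disordered Hamiltonian in a low-energy subspace \cite{PB}. Both constructions are finely tuned. Huang and Harrow \cite{HH} study rings with non-degenerate spectrum, whose eigenstates are translation invariant, and take $t\to\infty$ at fixed length. We work with open chains and prove bounds uniform in length and time, so there is no conflict.

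Several of our ideas have earlier sources. High barriers were used to exclude transport of one particle in \cite{SS,KMP}. Rare insulating regions cause subdiffusion in disordered interacting chains; see \cite{Agarwal} for the idea and \cite{DHO,DGHP} for proofs. In those works the barriers belong to the Hamiltonian, while ours belong to the state and must be shown to stay in place. Diagonalization by successive rotations follows \cite{Imbrie}, and cutting the chain at a state-dependent place follows \cite{DHasym,BD}. Lemma \ref{lem:frozen} is a variant of an observation in \cite[Section V\,A]{DHscen}. Proving generic non-degeneracy by specializing to free fermions is the method of \cite{KLW}; see also \cite{ST}. We reprove everything that we use from these papers.

\section{Model and Results}

\subsection{Model}

Let $\Lambda\subset\Z$ be a finite interval and $\N=\{0,1,\dots\}$. The Hilbert space is $\ell^2(\N^\Lambda)$, with basis vectors $\delta_\eta$ labelled by configurations $\eta=(\eta_x)_{x\in\Lambda}$. We write $N_x\delta_\eta=\eta_x\delta_\eta$, $N_I=\sum_{x\in I}N_x$ and $N=N_\Lambda$. To describe the boundary, we call the two sites adjacent to $\Lambda$ \emph{ghosts} and give them the fixed formal occupation number $\partial$.

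The Hamiltonian is $H=H_0+V$, with $H_0=\sum_{x\in\Lambda}U(N_x)$ and $V=\sum_x V_{x,x+1}$. The last sum runs over the bonds that meet $\Lambda$. The diagonal matrix elements of $V_{x,x+1}$ are $w(\eta_x,\eta_{x+1})$. If both sites are in $\Lambda$, it also has the off-diagonal elements
\[
\langle a-1,b|V_{x,x+1}|a,b-1\rangle=\langle a,b-1|V_{x,x+1}|a-1,b\rangle=g(a,b),\qquad a,b\ge1 .
\]
We call this transition a \emph{hop with labels} $a,b$. The functions $U,w,g$ are real and do not depend on $x$. We always assume that, for some $C_0$,
\begin{equation}\label{eq:Vbound}
|w(a,b)|+|g(a,b)|\le C_0(1+a+b)^2,
\end{equation}
where $\partial$ counts as $0$. The Bose-Hubbard hopping corresponds to $w=0$ and $g(a,b)=g\sqrt{ab}$. The \emph{addition energies} are
\[
E_k=U(k)-U(k-1),\qquad k\ge1 .
\]
A hop with labels $a,b$ changes $H_0$ by $\pm(E_a-E_b)$.

All operators in this paper commute with $N$. The eigenspaces of $N$ are finite dimensional, so there are no domain questions. We write $O(t)=\e^{itH}O\e^{-itH}$.

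\subsection{States}

For $\mu>0$ we set
\[
\omega(O)=\frac{\Tr \e^{-\mu N}O}{\Tr \e^{-\mu N}},\qquad \|O\|_\omega=\omega(O^*O)^{1/2}.
\]
In a sector of fixed $N$, this state gives equal weight to all eigenstates, and $\|\cdot\|_\omega$ is the normalized Hilbert-Schmidt norm. Let $\PP$ be the law of independent variables $\eta_x$ with $\PP(\eta_x\ge n)=\e^{-\mu n}$, and let $\EE$ be its expectation. Then
\[
\|O\|_\omega^2=\EE\|O\delta_\eta\|^2,\qquad \|AOB\|_\omega\le\|A\|\,\|O\|_\omega\|B\| .
\]

\subsection{Results}\label{sec:results}

For $m\ge2$ let
\[
k(m)=\begin{cases}m& m\text{ even},\\ m+6& m\text{ odd},\end{cases}\qquad\qquad \lambda_m=E_{k(m)} .
\]
Thus $\lambda_2,\lambda_3,\dots$ lists the addition energies in the order $E_2,E_9,E_4,E_{11},E_6,E_{13},\dots$ Given $\kappa>0$, we say that $U$ is \emph{$\kappa$-steep} if, for all large $m$,
\begin{equation}\label{eq:steep}
\lambda_m\ge2\qquad\text{and}\qquad \log\lambda_m\ge\exp(\e^{\kappa m})\,\log\lambda_{m-1}.
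\end{equation}
An example is $\lambda_m=\exp\exp\exp(2\kappa m)$. If $\lambda_m=\exp\exp\exp(m^2)$, then $U$ is $\kappa$-steep for every $\kappa$, and Theorems \ref{thm:nek} and \ref{thm:mbl} hold at all densities.

The words \emph{almost every $V$} have the following meaning. Fix any reference coupling that satisfies \eqref{eq:Vbound}, and any $\epsilon>0$. Draw the numbers $w(a,b)$ and $g(a,b)$ independently and uniformly within distance $\epsilon$ of their reference values. The statement then holds with probability one. The same numbers are used on every bond, so this introduces no disorder. Its role is that of a Diophantine condition in KAM theory.

Constants $C,c>0$ may depend on $U,V,\mu,\kappa$ and on the exponent $\alpha$ below. They never depend on $\Lambda$, on positions, or on time.

Our first result is a Nekhoroshev estimate with no restriction on time. Draw $\eta$ from $\PP$, evolve $\delta_\eta$ for a time $t$, and measure the occupation numbers. The outcome is $\eta'$ with probability $|\langle\delta_{\eta'},\e^{-itH}\delta_\eta\rangle|^2$. Let $\Delta_I(t)=\sum_{x\in I}(\eta'_x-\eta_x)$.

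\begin{theorem}\label{thm:nek}
Let $U$ be $\kappa$-steep. For almost every $V$ and every $\mu\in(0,\kappa)$ there is $C$ such that, for all intervals $I\subset\Lambda$, all $t\in\mathbb R$ and all $K\ge1$,
\[
\PP\big(|\Delta_I(t)|\ge K\big)\le CK^{-1/2},\qquad\qquad \omega\big((N_I(t)-N_I)^2\big)\le C|I|^{4/5}.
\]
\end{theorem}

The equilibrium fluctuations of $N_I$ are of order $|I|^{1/2}$. If the chain thermalized, $\Delta_I(t)$ would reach this size, and the second expression would become proportional to $|I|$. Instead, $\Delta_I(t)$ remains of order one in probability. The initial density profile is remembered forever.

Behind this estimate is the following diagonalization.

\begin{theorem}\label{thm:mbl}
Let $U$ be $\kappa$-steep. For almost every $V$, every $\mu\in(0,\kappa)$ and every $\alpha<1/2$ there is $C$ with the following property. For each $\Lambda$ there is a unitary $\Omega$ such that:
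\begin{enumerate}
\item $\Omega^*H\Omega$ is diagonal in the basis $(\delta_\eta)$.
\item If $O$ is bounded and supported in an interval $S\subset\Lambda$, and $R\ge1$, there are operators $O_R,O_R'$, supported within distance $R$ of $S$ and of norm at most $\|O\|$, with
\[
\|\Omega O\Omega^*-O_R\|_\omega+\|\Omega^*O\Omega-O_R'\|_\omega\le C\|O\|\,|S|^{1/2}R^{-\alpha}.
\]
\item If the $R$-neighbourhood of $S$ lies in $\Lambda$, then $O_R$ and $O_R'$ do not depend on $\Lambda$, and translating $O$ translates them.
\end{enumerate}
\end{theorem}

The operators $\tau_x=\Omega N_x\Omega^*$ commute with each other and with $H$, and their joint spectrum is simple. They are quasi-local, as one sees by applying the theorem to $\min(N_x,\log^2R)$. They therefore form a complete set of local integrals of motion. By the third point they converge in $\|\cdot\|_\omega$ as $\Lambda\uparrow\Z$, and their limits are translates of one another.

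The last result needs much less growth and no genericity. The particle current through the bond $(x,x+1)$ and the finite-time Green-Kubo conductivity are
\[
J_x=i[H,Q_x],\quad Q_x=\sum_{y>x}N_y,\qquad\qquad
\sigma_\Lambda(t)=\frac1{2t|\Lambda|}\,\omega\bigg(\Big(\int_0^t\sum_xJ_x(s)\,ds\Big)^2\bigg).
\]

\begin{theorem}\label{thm:cond}
Assume that, for some $c_0,\kappa>0$,
\begin{equation}\label{eq:expgap}
|E_a-E_b|\ge c_0\,\e^{\kappa\max(a,b)}\qquad\text{whenever $a\neq b$ and $\max(a,b)$ is large enough}.
\end{equation}
For every $V$ satisfying \eqref{eq:Vbound} and every $\mu\in(0,\kappa/20]$ there is $C$ such that, for all intervals $I\subset\Lambda$ and all $t\ge1$,
\[
\omega\big((N_I(t)-N_I)^2\big)\le Ct^{4\mu/\kappa},\qquad\qquad \sigma_\Lambda(t)\le Ct^{6\mu/\kappa-1}.
\]
In particular, $\lim_{t\to\infty}\sup_\Lambda\sigma_\Lambda(t)=0$.
\end{theorem}

Condition \eqref{eq:expgap} holds for $U(n)=\e^{\kappa n}$. For long intervals, diffusion would make the first expression grow as $t^{1/2}$. Our exponent is at most $1/5$, and it tends to zero at high density.

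\section{Outline of the proof}

Up to a constant, $H_0=\sum_kE_k\,\#\{x:\eta_x\ge k\}$. A hop with labels $a\ne b$ is far from resonance if $E_a$ or $E_b$ is huge. We delete such hops whenever one of these energies is among $\lambda_m,\lambda_{m+1},\dots$, and call the result $H^{(m)}$. Hops with $a=b$ are exactly resonant and have to be kept. They are the mobile resonances of \cite{DHscen}.

These resonances cannot move everything. A highly occupied site with sparsely occupied neighbours is frozen under $H^{(m)}$. Such sites cut the chain into independent cells of length about $\e^{\mu m}$. The deleted hops couple the cells only weakly, and this already gives Theorem \ref{thm:cond}.

For Theorem \ref{thm:mbl} we pass from $H^{(m)}$ to $H^{(m+1)}$ inside one cell. After a small rotation, the perturbation is of order $1/\lambda_m$. In a cell with $D$ states, distinct eigenvalues of $H^{(m)}$ are separated by roughly $\lambda_{m-1}^{-D^2}$ or more, for almost every $V$. By steepness, the perturbation is much smaller than this. The only remaining danger is exact degeneracy.

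Translation invariance does produce exact degeneracies. If three frozen sites carry the same number of particles, the two pieces between them can be interchanged at no cost in energy. The probability of such a pattern in a cell does not tend to zero as $m$ grows. This is why the odd addition energies lag behind the even ones. A high site first becomes able to switch between $2j$ and $2j+1$ particles, which lets particles pass through it. It becomes able to move only some steps later. In the step from $m$ to $m+1$, the positions of the opaque sites are therefore fixed, and the pieces between them typically have different lengths.

It remains to show that most eigenvalues are then simple. This is an algebraic property of the couplings, so one example suffices. We choose couplings for which the parities of the occupation numbers move as free fermions, and we use Galois theory to exclude coincidences between sums of one-particle energies. The rotation at step $m$ is then close to the identity on all but a fraction of about $\e^{-\mu m}$ of the states, and these errors are summable.

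\section{Geometry of resonances}\label{sec:geom}

\subsection{Preliminary definitions}

Let $m\ge2$. An integer $k\ge1$ is \emph{closed at level $m$} if $k=k(j)$ for some $j\ge m$. That is, $k$ is even and at least $m$, or odd and at least $m+6$. Otherwise $k$ is \emph{open}. A hop is \emph{kept} at level $m$ if its labels are equal or both open. We obtain $H^{(m)}$ from $H$ by deleting the other hops.

The \emph{band} $\beta_m(n)$ of an occupation number $n$ is the number of closed $k\le n$. Let $h_m$ be the even one of the numbers $m+5$ and $m+6$. The following facts are immediate.
\begin{itemize}
\item[(B1)] If $n<m$, then $\beta_m(n)=0$.
\item[(B2)] Each $n\ge h_m$ is alone in its band. All odd $k<h_m$ are open, so $2j$ and $2j+1$ share a band if $2j<h_m$.
\item[(B3)] The number $h_m$ is closed at level $m+1$, and $\beta_m(h_m)\ge\beta_{m+1}(h_m)\ge3$.
\end{itemize}

The \emph{band sequence} of $\eta$ is $(\beta_m(\eta_x))_{x\in\Lambda}$. An \emph{exchange} swaps two adjacent entries that differ by one. We write $\eta\sim_m\eta'$ if the band sequences are connected by exchanges. A kept hop either leaves the band sequence unchanged or performs an exchange. Hence $H^{(m)}$ connects only equivalent configurations. Moreover $\eta\sim_m\eta'$ implies $\eta\sim_{m+1}\eta'$, because the bands at level $m+1$ are obtained by merging two consecutive bands at level $m$.

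\subsection{Walls and cells}

A site $x$ is an \emph{$m$-wall} of $\eta$ if $\eta'_x=\eta_x$ for all $\eta'\sim_m\eta$. By (B2), this requires $\eta_x\ge h_m$. Ghosts also count as walls. Every $(m+1)$-wall is an $m$-wall.

\begin{lemma}\label{lem:frozen}
Suppose that $\beta_m(\eta_x)\ge3$ and that the neighbours of $x$ in $\Lambda$ are in band $0$. Then $\beta_m(\eta'_x)=\beta_m(\eta_x)$ for all $\eta'\sim_m\eta$.
\end{lemma}

\begin{proof}
Follow the entry $0$ that starts at $x-1$ through a sequence of exchanges. It can be exchanged only with an entry $1$. As long as the entry at $x$ has not moved, all entries between this $0$ and $x$ are therefore equal to $1$. So the left neighbour of $x$ is $0$ or $1$, and the same holds on the right. Neither can be exchanged with an entry that is at least $3$.
\end{proof}

We call $x$ \emph{$m$-guarded} if $\eta_x\ge h_m$ and its neighbours in $\Lambda$ carry fewer than $m$ particles. By the lemma and (B1)--(B3), such a site is an $m$-wall, in $\Lambda$ and in every subinterval that contains it. Considering disjoint triples of sites, we get
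\begin{equation}\label{eq:guard}
\PP(\text{$r$ given consecutive sites contain no $m$-guarded site})\le C\exp(-cr\e^{-\mu m}).
\end{equation}
We will use the length
\[
R_m=\lceil m^2\e^{\mu m}\rceil .
\]
For $r=R_m$, the bound in \eqref{eq:guard} is at most $C\e^{-cm^2}$.

No exchange involves a wall. The equivalence class of $\eta$ is therefore the product of the classes of its restrictions to the intervals between walls. In particular, \emph{if $y<z$ are walls, the walls between them are those of the restriction of $\eta$ to $(y,z)$, regarded as a chain of its own.}

Let $B$ be a non-empty interval between two consecutive $m$-walls. The \emph{$m$-cell} of $\eta$ on $B$ is the finite set $\cC$ of configurations on $B$ that are equivalent to the restriction of $\eta$ and have the same particle number. The occupation numbers of the two walls, called the \emph{boundary values}, are part of the data of the cell. We identify cells that are translates of each other.

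The \emph{$m$-block} of $\eta$ is the product of its cells, with the occupation numbers of the walls held fixed. The blocks partition $\N^\Lambda$, and $\PP$ is constant on each of them. The operator $H^{(m)}$ preserves the span of each block. It acts there as a constant plus a sum of operators $H^{(m)}_\cC$ on the factors $\ell^2(\cC)$. Here $H^{(m)}_\cC$ consists of the on-site terms in $B$, the kept hops in $B$, and the diagonal terms of the bonds that meet $B$.

Each $(m+1)$-block is a union of $m$-blocks. Likewise, an $(m+1)$-cell $\cC$ on $B$ is a union of $m$-blocks of the chain $B$. So $H^{(m)}_\cC$ is defined for $(m+1)$-cells as well.

\section{Level spacings in a cell}\label{sec:spacing}

In this section and the next two, $U$ is $\kappa$-steep. We write
\[
L=L_m=\tfrac14\e^{\kappa m}.
\]

\subsection{Regular cells}

An $(m+1)$-cell $\cC$ on $B$ is \emph{regular} if the following conditions hold.
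\begin{itemize}
\item[(R1)] Its length, its particle number, and its boundary values other than $\partial$ are at most $L$.
\item[(R2)] The set $\sX=\{x\in B:\eta_x\ge h_m\}$ is the same for all $\eta\in\cC$.
\item[(R3)] The $|\sX|+1$ intervals into which $\sX$ cuts $B$ have pairwise distinct lengths, all at least $3$.
\end{itemize}
A configuration of a regular cell is \emph{mixed} if each of these intervals contains both an even and an odd occupation number. Let $\cC_{\rm u}$ be the set of unmixed configurations.

If $k$ is closed at level $m+1$, the number of sites with $\eta_x\ge k$ is constant on $\cC$. Let $M$ be the number of sites of $B$ with $\eta_x\ge k(m)$. Then
\begin{equation}\label{eq:split}
H^{(m)}_\cC=\text{const}+\lambda_mM+A,\qquad\qquad H^{(m+1)}_\cC=H^{(m)}_\cC+T .
\end{equation}
The matrix $A$ consists of the hops kept at level $m$ and of the diagonal bond terms, with $w$ replaced by
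\[
\tilde w(a,b)=w(a,b)+\sum_{k\le a,\ k\text{ open at level }m}E_k .
\]
The sum is zero for $a=\partial$. The matrix $T$ consists of the hops with one label equal to $k(m)$ and the other open at level $m$. Thus $A$ commutes with $M$, while $T$ changes $M$ by $\pm1$. For large $m$, all open $k$ satisfy $|E_k|\le\lambda_{m-1}$. Under (R1) we therefore have
\begin{equation}\label{eq:norms}
\|A\|\le CL^3\lambda_{m-1},\qquad\qquad\|T\|\le CL^3 .
\end{equation}

\begin{proposition}\label{prop:spacing}
For almost every $V$, the following holds for all large $m$ and all regular $(m+1)$-cells $\cC$.
\begin{enumerate}
\item The matrix $A$ has at least $|\cC|-2|\cC_{\rm u}|$ simple eigenvalues.
\item Distinct eigenvalues of $A$ differ by at least $\gamma_m:=\lambda_{m-1}^{-20^{L}}$.
\end{enumerate}
\end{proposition}

\subsection{Sums of one-particle energies}

Let $\F_0$ be a field of characteristic zero, let $u,v$ be indeterminates, and put $\F=\F_0(u,v)$. A symmetric tridiagonal matrix of size at least $3$ is \emph{admissible} if its entries next to the diagonal are non-zero elements of $\F_0$, and its diagonal is $(u+s,0,\dots,0,v)$ with $s\in\F_0$. Eigenvalues are taken in an algebraic closure of $\F$. The proof below shows that they are simple.

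\begin{lemma}\label{lem:galois}
Let $\ell_1,\dots,\ell_n\ge3$ be distinct, and let $\sJ_i,\sJ_i'$ be admissible matrices of size $\ell_i$. Let $I_i,I_i'$ be non-empty proper subsets of their spectra. Suppose that
\[
\sum_i\sum_{\xi\in I_i}\xi=\sum_i\sum_{\xi\in I_i'}\xi .
\]
Then, for each $i$, the matrices $\sJ_i$ and $\sJ_i'$ have the same diagonal and the same squared off-diagonal entries, and $I_i=I_i'$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Galois group of the field generated over $\F$ by the eigenvalues of all the matrices.

\emph{Step 1: $\mathcal G$ is doubly transitive on each spectrum.} Let $\sJ$ be one of the matrices, of size $\ell$. Let $P(z)=\det(z-\sJ)$, and let $P_j$ be the same determinant with the first $j$ rows and columns removed. Then
\[
P=(z-u-s)P_1-\sJ_{12}^2P_2 .
\]
This three-term recursion continues down to $P_\ell=1$, so $P_1$ and $P_2$ are coprime. Hence $P$ has degree one in $u$ with coprime coefficients, and it is irreducible over $\F$ by Gauss's lemma. Expanding from the other end shows in the same way that $P_1$ is irreducible over $\F_1=\F_0(v)$.

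We have $u^{-1}P=-P_1+O(1/u)$. By Hensel's lemma, each of the $\ell-1$ roots of $P_1$ is the constant term of exactly one root of $P$ in $\overline{\F}_1[[1/u]]$. The remaining root is $\xi_*=u+O(1)$, as the trace shows. We may thus place all eigenvalues of all the matrices in $\overline{\F}_1((1/u))$.

The group $\mathrm{Gal}(\overline{\F}_1/\F_1)$ acts on the coefficients of these Laurent series and fixes $\F$. It induces a subgroup $\mathcal D\subset\mathcal G$. For each of the matrices, $\mathcal D$ fixes $\xi_*$, the only root with a pole. It permutes the other roots transitively, because $P_1$ is irreducible. Since $P$ is irreducible too, $\mathcal G$ is doubly transitive.

\emph{Step 2: an irreducible module.} Put $\bar\xi=\xi-\ell^{-1}\Tr\sJ$, and let $\mathcal V(\sJ)$ be the $\Q$-span of the $\ell$ elements $\bar\xi$. It is a non-zero quotient of the $\mathcal G$-module $\Q^\ell/\text{constants}$, which is irreducible by double transitivity. So $\mathcal V(\sJ)$ is irreducible of dimension $\ell-1$, and the only rational relation among the $\bar\xi$ is that their sum vanishes. As $\mathcal D$ has two orbits on the spectrum, its fixed vectors in $\mathcal V(\sJ)$ are the multiples of $\bar\xi_*$.

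\emph{Step 3: comparison.} Let $y_i=\sum_{\xi\in I_i}\bar\xi$ and define $y_i'$ similarly. These elements are non-zero, and $\sum_i(y_i-y_i')\in\F$ by hypothesis. The group $\mathcal G$ acts trivially on $\F$. The element $y_i-y_i'$ lies in a sum of irreducible modules of dimension $\ell_i-1\ge2$, and these dimensions are distinct. Isotypic components are linearly independent, so $y_i=y_i'$ for each $i$.

Fix $i$ and drop the index. The irreducible modules $\mathcal V(\sJ)$ and $\mathcal V(\sJ')$ share a non-zero vector, so they coincide. By Step 2, $\bar\xi_*'$ is a rational multiple of $\bar\xi_*$. Both are $(1-1/\ell)u+O(1)$, so they are equal. Thus $\xi_*=\xi_*'+z_0$ with $z_0=(s-s')/\ell\in\F_0$. By irreducibility, $\det(z-\sJ')=P(z+z_0)$.

Comparing the coefficients of $u$, we see that $P_1(z+z_0)$ is the polynomial $P_1$ associated with $\sJ'$. For both matrices the roots of $P_1$ sum to $v$, so $z_0=0$. Hence $s=s'$, and the two matrices have the same $P$ and $P_1$. The recursion then determines the squared off-diagonal entries one by one. Finally, $y=y'$ forces the difference of the indicator functions of $I$ and $I'$ to be constant. Both sets are non-empty and proper, so they are equal.
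\end{proof}

\subsection{Proof of Proposition \ref{prop:spacing}}

Fix a regular cell and put $D=|\cC|$. By (R1), $D\le4^L$. Each entry of $A$ is a linear form with integer coefficients in the variables $\tilde w(a,b)$ and $g(a,b)$.

\paragraph{A solvable choice of couplings.} Take indeterminates $s_p$ and $g_{jj'}$, and let $\F_0$ be the field that they generate over $\Q$. For $b<h_m$, and for $p\ge h_m$ or $p=\partial$, set
\[
\tilde w(p,b)=(u+s_p)\,(b\bmod2),\qquad\tilde w(b,p)=v\,(b\bmod 2).
\]
Set $g(2j+1,2j'+1)=g_{jj'}$ when both labels are smaller than $h_m$. These hops are kept at level $m$, by (B2). Set all other variables to zero.

With this choice, $A$ conserves the occupation numbers on $\sX$ and the integers $j_x=\lfloor\eta_x/2\rfloor$ for $x\notin\sX$. It also conserves the number $n_i$ of odd sites in each of the intervals of (R3), whose lengths we call $\ell_i$. By (B2), $\cC$ is a union of complete sectors of these conserved quantities.

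In a sector, the odd sites hop as hard-core particles. On the $i$th interval, the one-particle matrix is the admissible matrix $\sJ_i$ with off-diagonal entries $g_{j_xj_{x+1}}$ and with $s=s_p$, where $p$ is the occupation number just to the left of the interval. Hard-core particles on an open chain are free fermions. The eigenvalues of $A$ in the sector are therefore the sums $\sum_i\sum_{\xi\in I_i}\xi$, where $I_i$ is any set of $n_i$ eigenvalues of $\sJ_i$.

The mixed configurations make up the sectors with $0<n_i<\ell_i$ for all $i$. By (R2), the lengths $\ell_i$ are the same in all sectors. The diagonals and the squared off-diagonal entries of the $\sJ_i$ determine all the $j_x$ and all the occupation numbers on $\sX$. Lemma \ref{lem:galois} thus shows that the eigenvalues from the mixed sectors are all distinct. For this choice of couplings, $A$ has at least $D-|\cC_{\rm u}|$ distinct eigenvalues.

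\paragraph{General couplings.} For $1\le r\le D$ let
\[
\Phi_r=\det\big(\Tr A^{i+j}\big)_{0\le i,j<r}.
\]
This is a polynomial in $\tilde w$ and $g$ with integer coefficients and degree at most $D^2$. By the Cauchy-Binet formula, it is the sum of the squared Vandermonde determinants of all choices of $r$ among the $D$ eigenvalues. If $A$ has exactly $r$ distinct eigenvalues $e_i$, with multiplicities $\nu_i$, then $\Phi_{r'}=0$ for $r'>r$ and
\begin{equation}\label{eq:subdisc}
\Phi_r=\prod_i\nu_i\prod_{i<j}(e_i-e_j)^2\ne0 .
\end{equation}
From now on, let $r$ be the largest index for which $\Phi_r$ is not the zero polynomial. The solvable choice shows that $r\ge D-|\cC_{\rm u}|$. Wherever $\Phi_r\ne0$, the matrix $A$ has exactly $r$ distinct eigenvalues. At least $2r-D\ge D-2|\cC_{\rm u}|$ of them are then simple.

\paragraph{Small denominators.} Let $\Phi$ be a non-zero polynomial with integer coefficients and degree at most $d$, in independent variables that are uniform on intervals of length $2\epsilon$. Then
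\begin{equation}\label{eq:sublevel}
\mathrm{Prob}\big(|\Phi|<\rho^d\big)\le d\rho/\epsilon,\qquad0<\rho\le1 .
\end{equation}
This follows by induction on the number of variables, the case of a constant being clear. Let $d_1$ be the degree in the first variable. The corresponding leading coefficient has degree at most $d-d_1$. If its modulus is at least $\rho^{d-d_1}$, and the first variable is at distance at least $\rho$ from the $d_1$ roots, then $|\Phi|\ge\rho^d$. The second condition fails with probability at most $d_1\rho/\epsilon$.

We apply \eqref{eq:sublevel} to $\Phi_r$ with $d=D^2\le16^L$ and $\rho=\e^{-5L}$. An $(m+1)$-cell is determined by its boundary values and any one of its configurations. So there are at most $5^L$ regular cells when $m$ is large. The total probability of failure at step $m$ is at most $(80\,\e^{-5})^L/\epsilon$, which is summable in $m$. By the Borel-Cantelli lemma, almost surely $|\Phi_r|\ge\e^{-5LD^2}$ for all regular cells and all large $m$. This gives the first claim.

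Let $\gamma$ be the smallest distance between distinct eigenvalues. From \eqref{eq:norms}, \eqref{eq:subdisc} and $\prod_i\nu_i\le2^D$ we get
\[
\e^{-5LD^2}\le2^D\gamma^2\,(CL^3\lambda_{m-1})^{D^2}.
\]
Since $D^2\le16^L$ and $\lambda_{m-1}\ge2$, this gives $\log(1/\gamma)\le20^L\log\lambda_{m-1}$ for large $m$. \qed

\section{Proof of Theorem \ref{thm:mbl}}

We fix $V$ for which Proposition \ref{prop:spacing} holds, and $\mu\in(0,\kappa)$.

\subsection{Construction of $\Omega$}

We define unitaries $\Omega_m$ by induction. Each $\Omega_m$ preserves the $m$-blocks. On a block it is the tensor product, over the cells, of unitaries $\Omega_{m,\cC}$. The unitary $\Omega_{m,\cC}$ depends only on $\cC$, and its columns are eigenvectors of $H^{(m)}_\cC$. For $m=2$ we make any such choice.

Given $\Omega_m$ and an $(m+1)$-cell $\cC$, the same product formula defines a unitary $\Omega_{m,\cC}$ on $\ell^2(\cC)$ that diagonalizes $H^{(m)}_\cC$. Among the unitaries that diagonalize $H^{(m+1)}_\cC$, we choose $\Omega_{m+1,\cC}$ to minimize
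\[
d(\cC)=\frac1{|\cC|}\,\|\Omega_{m+1,\cC}-\Omega_{m,\cC}\|_{\rm HS}^2 .
\]
A minimizer exists by compactness, and $d(\cC)\le4$. Note that on an $(m+1)$-block, both $\Omega_m$ and $\Omega_{m+1}$ are tensor products over the $(m+1)$-cells.

On a sector with $N<m$ we have $H^{(m)}=H^{(m+1)}=H$, and the sector is a single cell. Hence $\Omega_{m+1}=\Omega_m$ there. The limit $\Omega=\lim_m\Omega_m$ therefore exists on every sector, and it diagonalizes $H$. This is the first claim of the theorem.

For $x\in\Lambda$, let $d_m(x)=d(\cC)$, where $\cC$ is the $(m+1)$-cell of $\eta$ that contains $x$. Put $d_m(x)=0$ if $x$ is an $(m+1)$-wall.

\begin{proposition}\label{prop:sum}
For all $m\ge2$ and $x\in\Lambda$,
\[
\sum_{k\ge m}\big(\EE\,d_k(x)\big)^{1/2}\le Cm^3\e^{-\mu m/2}+C\e^{-c|\Lambda|}.
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:sum}}

Since $d_m\le4$, we may assume that $m$ is large.

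\begin{lemma}\label{lem:step}
If $m$ is large and $\cC$ is a regular $(m+1)$-cell, then $d(\cC)\le\e^{-L}+8|\cC_{\rm u}|/|\cC|$.
\end{lemma}

\begin{proof}
Write $T=T_++T_-$, where $T_\pm$ changes $M$ by $\pm1$. Then $T_-=T_+^*$ and $\|T_\pm\|\le\|T\|$. The operator $\Gamma=(T_+-T_-)/\lambda_m$ is anti-Hermitian and satisfies $[\Gamma,\lambda_mM]=-T$. By \eqref{eq:split},
\[
\e^{\Gamma}H^{(m+1)}_\cC\e^{-\Gamma}=H^{(m)}_\cC+Z,\qquad
Z=\e^\Gamma A\e^{-\Gamma}-A+\int_0^1\big(\e^\Gamma T\e^{-\Gamma}-\e^{s\Gamma}T\e^{-s\Gamma}\big)\,ds .
\]
From \eqref{eq:norms}, $\|Z\|\le2\|\Gamma\|(\|A\|+\|T\|)\le CL^6\lambda_{m-1}/\lambda_m$. Condition \eqref{eq:steep} reads $\lambda_m\ge\lambda_{m-1}^{\exp(4L)}$, and $\e^4>20$. Hence, for large $m$,
\[
\|\Gamma\|\le\e^{-L},\qquad\|Z\|\le\e^{-L}\gamma_m,\qquad\lambda_m-2\|A\|\ge\gamma_m .
\]

An eigenvector $\psi$ of $A$ with a simple eigenvalue is also an eigenvector of $M$, and hence of $H^{(m)}_\cC$. By Proposition \ref{prop:spacing} and the last inequality, its eigenvalue for $H^{(m)}_\cC$ is simple and at distance at least $\gamma_m$ from the others. We may therefore take $\psi$ to be a column of $\Omega_{m,\cC}$.

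Perturbation theory for an isolated simple eigenvalue gives a unit eigenvector $\varphi$ of $H^{(m)}_\cC+Z$ with $\|\varphi-\psi\|\le C\e^{-L}$. The eigenvalue moves by at most $\|Z\|$, so different columns $\psi$ give orthogonal vectors $\varphi$. The vectors $\e^{-\Gamma}\varphi$ are orthonormal eigenvectors of $H^{(m+1)}_\cC$. We use them as the corresponding columns of a unitary, and complete them to an orthonormal eigenbasis.

Each of these columns contributes at most $C\e^{-2L}$ to the squared distance from $\Omega_{m,\cC}$. There are at most $2|\cC_{\rm u}|$ other columns, and each contributes at most $4$.
\end{proof}

Call $\eta$ \emph{bad} if $x$ lies in an $(m+1)$-cell that is irregular, or that is regular with $\eta$ unmixed in it. Since $\PP$ is constant on blocks, Lemma \ref{lem:step} gives
\begin{equation}\label{eq:dbad}
\EE\,d_m(x)\le\e^{-L}+8\,\PP(\eta\text{ is bad}).
\end{equation}

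Let $Y=\Lambda\cap[x-R_m,x+R_m]$. We call \emph{marks} the two ghosts and the sites of $Y$ with $\eta_y\ge h_m$. Consider the following events.
\begin{enumerate}
\item On one side of $x$, the set $Y$ does not reach the end of $\Lambda$ and contains no $(m+1)$-guarded site. By \eqref{eq:guard}, this has probability at most $C\e^{-cm^2}$.
\item $Y$ contains more than $L$ particles. Since $\mu<\kappa$, we have $R_m/L\to0$. An exponential moment bound gives probability at most $C\e^{-cL}$.
\item A mark in $Y$ has a neighbour in $\Lambda$ with at least $m$ particles. The probability is at most $CR_m\e^{-2\mu m}$.
\item Two marks, not both ghosts, are at distance at most $m^2$. The probability is at most $Cm^2(R_m\e^{-2\mu m}+\e^{-\mu m})$.
\item There are marks $y_1<y_2\le y_3<y_4$ with $y_2-y_1=y_4-y_3$. Suppose that $q$ distinct sites among them are not ghosts, where $1\le q\le4$. The linear relation leaves at most $CR_m^{q-1}$ choices, each of probability at most $\e^{-q\mu m}$. The total is at most $Cm^6\e^{-\mu m}$.
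\item There are $m^2$ consecutive sites of $Y$ whose occupation numbers have the same parity. The probability is at most $CR_m\e^{-cm^2}$.
\end{enumerate}
Together they have probability at most $Cm^6\e^{-\mu m}$. Suppose that none of them occurs and that $x$ is not an $(m+1)$-wall.

Excluding the first two events, the cell of $x$ lies in $Y$, is bounded by marks, and satisfies (R1).

Excluding the third, Lemma \ref{lem:frozen} applies at level $m+1$ to every site of $\sX$, by (B1) and (B3). The bands of these sites are thus the same for all configurations of the cell. Since $h_m$ is closed at level $m+1$, these sites always carry at least $h_m$ particles, and the number of such sites is constant. This is (R2).

If $|\Lambda|\ge m^2$, excluding the last three events gives (R3) and shows that $\eta$ is mixed. If $|\Lambda|<m^2$, excluding the fourth event shows that the ghosts are the only marks. The cell then covers $\Lambda$. It is regular if $|\Lambda|\ge3$, and $\eta$ is unmixed only if all parities agree, which has probability at most $2\e^{-c|\Lambda|}$. In all cases, \eqref{eq:dbad} gives
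\[
\EE\,d_m(x)\le Cm^6\e^{-\mu m}+C\e^{-c|\Lambda|}.
\]

To make the last term summable in $m$, recall that $d_m(x)=0$ when $N<m$. Hence also $\EE\,d_m(x)\le4\,\PP(N\ge m)\le\e^{C|\Lambda|-\mu m/2}$. The minimum of this bound and $C\e^{-c|\Lambda|}$ is at most any weighted geometric mean of the two. Giving the new bound a small weight, we obtain, with a smaller $c$,
\[
\EE\,d_m(x)\le Cm^6\e^{-\mu m}+C\e^{-c(|\Lambda|+m)} .
\]
Taking square roots and summing proves the proposition. \qed

\subsection{Locality}

Let $F$ be a bounded operator that preserves the $(k+1)$-blocks. Suppose that on each block it acts only on the cell containing $x$, and as a scalar if $x$ is a wall. When $F$ is conjugated by $\Omega_k$ or $\Omega_{k+1}$, the factors belonging to the other cells cancel. Since $\PP$ is constant on blocks,
\begin{equation}\label{eq:onestep}
\|\Omega_{k+1}F\Omega_{k+1}^*-\Omega_kF\Omega_k^*\|_\omega\le2\|F\|\,\big(\EE\,d_k(x)\big)^{1/2}.
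\end{equation}
The same bound holds with the unitaries replaced by their adjoints.

Now let $O$ be supported in $S$, with $\|O\|\le1$, and fix $x\in S$. Let $\Pi_k$ be the projection on the configurations with fewer than $k$ particles at each site of $S$. Then
\[
\|O-\Pi_kO\Pi_k\|_\omega\le2|S|^{1/2}\e^{-\mu k/2}.
\]
The operator $\Pi_kO\Pi_k$ conserves $N_S$ and the band sequences at levels $k$ and $k+1$. It therefore preserves the blocks at both levels. It vanishes on a block that has a wall in $S$, and on any other block it acts only on the cell containing $S$. So \eqref{eq:onestep} applies to it.

We sum over $k\ge m$ and use Proposition \ref{prop:sum}. As $\Omega_kO\Omega_k^*\to\Omega O\Omega^*$ in $\|\cdot\|_\omega$, this gives
\begin{equation}\label{eq:tail}
\|\Omega O\Omega^*-\Omega_m\Pi_mO\Pi_m\Omega_m^*\|_\omega\le C|S|^{1/2}m^3\e^{-\mu m/2}+C\e^{-c|\Lambda|}.
\end{equation}

If $|\Lambda|\le R$, we take $O_R=\Omega O\Omega^*$. Otherwise, for $R<R_2$ we take $O_R=0$, at the cost of increasing $C$. In the remaining case, let $m$ be the largest integer with $R_m\le R$. Let $Y$ be the set of sites of $\Lambda$ within distance $R$ of $S$, and let $\Omega_m^Y$ be the unitary $\Omega_m$ of the chain $Y$. We define
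\[
O_R=\Omega^Y_m\,\Pi_mO\Pi_m\,(\Omega^Y_m)^* .
\]
This operator is supported in $Y$, has norm at most one, and satisfies the third claim of the theorem.

Suppose that, on each side of $S$, the set $Y$ either reaches the end of $\Lambda$ or contains an $m$-guarded site of $\eta$. Then the chains $Y$ and $\Lambda$ have the same walls in $S$. If there are none, they have the same cell containing $S$. In either case, $O_R$ and $\Omega_m\Pi_mO\Pi_m\Omega_m^*$ agree on $\delta_\eta$. By \eqref{eq:guard}, their difference has $\omega$-norm at most $C\e^{-cm^2}$.

We combine this with \eqref{eq:tail}, using $|\Lambda|>R$, $m\le C\log R$ and $\e^{\mu m}\ge cR/\log^2R$. The result is
\[
\|\Omega O\Omega^*-O_R\|_\omega\le C|S|^{1/2}R^{-1/2}\log^4R .
\]
The proof for $\Omega^*O\Omega$ is the same. \qed

\section{Proof of Theorem \ref{thm:nek}}

Let $x\in\Lambda$, $0<\theta\le1$ and $F=\e^{i\theta Q_x}$. We first show that
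\begin{equation}\label{eq:F}
\|\Omega F\Omega^*-F\|_\omega\le C\theta^{1/4}.
\end{equation}
If $|\Lambda|\le\theta^{-1/2}$, this follows from $\|F-1\|_\omega\le\theta\|N\|_\omega\le C\theta^{1/2}$. Assume that $|\Lambda|>\theta^{-1/2}$.

On a block, all cells and walls have fixed particle numbers. So $F$ acts as a phase times a unitary on the cell containing $x$, and \eqref{eq:onestep} applies at every level. On an $m$-block in which this cell holds $n$ particles, $F$ is within $\theta n$ of a scalar. There, $\Omega_mF\Omega_m^*-F$ has norm at most $\min(2,2\theta n)$. By \eqref{eq:guard} and an exponential moment bound, $n\le CR_m$ except with probability $C\e^{-cm^2}$. With Proposition \ref{prop:sum}, we get
\[
\|\Omega F\Omega^*-F\|_\omega\le C\big(\theta m^2\e^{\mu m}+m^3\e^{-\mu m/2}+\e^{-c|\Lambda|}\big).
\]
Choosing $m$ so that $\e^{\mu m}$ is comparable to $\theta^{-2/3}$ proves \eqref{eq:F}.

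The operator $\Omega F\Omega^*$ commutes with $H$, because $F$ and $\Omega^*H\Omega$ are both diagonal. Hence $\|F(t)-F\|_\omega\le C\theta^{1/4}$ for all $t$. Now $N_I$ is the difference of two operators $Q_x$, one of which may be the conserved operator $N$. The same bound therefore holds for $\e^{i\theta N_I}$, and
\[
2\,\EE\big[1-\cos\theta\Delta_I(t)\big]=\big\|[\e^{i\theta N_I},\e^{-itH}]\big\|_\omega^2\le C\theta^{1/2}.
\]
For $K\ge2$ we average over $\theta\in(0,2/K)$. The average of $1-\cos\theta\Delta$ is at least $1/2$ when $|\Delta|\ge K$. This proves the first claim.

Both $\eta$ and $\eta'$ have law $\PP$, so $\EE\,\Delta_I(t)^8\le C|I|^4$. Splitting according to whether $|\Delta_I(t)|\le K$, we find
\[
\omega\big((N_I(t)-N_I)^2\big)=\EE\,\Delta_I(t)^2\le CK^{3/2}+C|I|^4K^{-6}.
\]
The choice $K=|I|^{8/15}$ gives the second claim. \qed

\section{Proof of Theorem \ref{thm:cond}}

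This section uses only Section \ref{sec:geom}. We assume \eqref{eq:expgap} and $\mu\le\kappa/20$. Let $m$ be large and put $R=R_m$, so that $R^6\le C\e^{\kappa m}$.

\subsection{Decomposition of the current}

We show that, for each bond $(x,x+1)$ in $\Lambda$,
\begin{equation}\label{eq:decomp}
J_x=i[H,W_x]+G_x,\qquad\|W_x\|_\omega\le CR,\qquad\|G_x\|_\omega\le CR^7\e^{-\kappa m},
\end{equation}
where $W_x$ and $G_x$ have zero mean and are supported within distance $R+2$ of $x$.

Let $Y=\Lambda\cap[x-R,x+R]$. Let $b(\eta)$ be the first $m$-wall to the right of $x$ for the restriction of $\eta$ to the chain $Y$. It may be the ghost of $Y$. Define the diagonal operators
\[
W'=\sum_{y\in Y,\ x<y\le b(\eta)}N_y,\qquad\qquad\widetilde Q=Q_x-W' .
\]
Then $J_x=i[H,W']+i[V,\widetilde Q]$. Only hops on bonds that meet $Y$ can change $\widetilde Q$. We write $i[V,\widetilde Q]=G'+G''$, where $G'$ comes from the hops kept at level $m$ and $G''$ from the others.

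Let $K$ be one plus the number of particles within distance $R+2$ of $x$. It commutes with $W'$, $G'$, $G''$, and with the terms of $V$ that meet their supports. On an eigenspace of $K$, each of these terms of $V$ has norm at most $CK^2$, and a hop changes $\widetilde Q$ by at most $K$. So $G'$ and $G''$ have norm at most $CRK^3$ there. We also have $\EE K^q\le C_qR^q$ for every $q$.

\emph{Kept hops.} A kept hop inside $Y$ preserves the walls of $Y$ and does not involve any of them. It therefore leaves $\widetilde Q$ unchanged. There remain the hops on the two bonds that leave $Y$. Suppose that, on each side of $x$, the set $Y$ either reaches the end of $\Lambda$ or contains an $m$-guarded site within distance $R-2$ of $x$. These sites remain guarded after such a hop, so $b(\eta)$ and $\widetilde Q$ do not change. By \eqref{eq:guard}, $G'\delta_\eta=0$ outside an event of probability $C\e^{-cm^2}$. The Cauchy-Schwarz inequality then gives $\|G'\|_\omega\le CR^4\e^{-cm^2}$.

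\emph{Deleted hops.} A deleted hop has two different labels, one of which is at least $m$. By \eqref{eq:expgap}, it changes $H_0$ by at least $c_0\e^{\kappa m}$. Let $W''$ be obtained from $G''$ by dividing each non-zero matrix element $\langle\delta_{\eta'},G''\delta_\eta\rangle$ by $i(H_0(\eta')-H_0(\eta))$. Then $i[H_0,W'']=G''$, and on an eigenspace of $K$,
\[
\|W''\|\le CRK^3\e^{-\kappa m},\qquad\|[V,W'']\|\le CR^2K^5\e^{-\kappa m}.
\]

We set $W_x=W'+W''-\omega(W'+W'')$ and $G_x=G'-i[V,W'']$. The identity, the bounds and the supports in \eqref{eq:decomp} follow. Finally $\omega(G_x)=0$, because $G_x$ is a commutator with $H$ and the state is stationary.

\subsection{Bounds on the integrated current}

Integrating \eqref{eq:decomp} gives
\[
\int_0^tJ_x(s)\,ds=W_x(t)-W_x+\int_0^tG_x(s)\,ds .
\]
Take $m=m_0+\lceil\frac3{2\kappa}\log t\rceil$, with $m_0$ a large constant. Then
\[
\e^{\kappa m}\ge t^{3/2},\qquad R\le Ct^{3\mu/(2\kappa)}(1+\log t)^2\le Ct^{2\mu/\kappa}.
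\]
Since $9\mu/\kappa<1/2$, we also have $R^6\le Ct^{1/2}$. Hence $t\|G_x\|_\omega\le CR$. By stationarity, the integrated current through one bond has $\omega$-norm at most $CR$. The operator $N_I(t)-N_I$ is a difference of at most two such integrals, which proves the first claim.

The state $\omega$ is a product state, so operators with zero mean and disjoint supports are orthogonal. Therefore
\[
\Big\|\sum_xW_x\Big\|_\omega^2\le C|\Lambda|R^3,\qquad\qquad t^2\Big\|\sum_xG_x\Big\|_\omega^2\le C|\Lambda|R^3 .
\]
It follows that $\sigma_\Lambda(t)\le CR^3/t\le Ct^{6\mu/\kappa-1}$. \qed

\end{document}
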